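\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[noend]{algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Independent Set on $P_k$-Free Graphs in Time $n^{O(\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an algorithm that finds a maximum weight independent set of an $n$-vertex graph with no induced path on $k$ vertices in time $n^{O(k^{21}\log n)}$. For every fixed $k$ this improves on the running times $n^{O(\log^3 n)}$ of [Gartland and Lokshtanov, FOCS'20] and $n^{O(\log^2 n)}$ of [Pilipczuk, Pilipczuk and Rz\k{a}\.zewski, SOSA'21].

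We also show that the running time becomes polynomial if, in addition to $P_k$, any one fixed split graph is excluded as an induced subgraph. In particular, for every $k$ the problem is solvable in polynomial time on $P_k$-free graphs of bounded clique number. This was previously known for $k\le 7$ [Chudnovsky et al., ISAAC'25]. Whether there is a polynomial time algorithm for all $P_k$-free graphs remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

A set of vertices in a graph is {\em independent} if it spans no edge. In {\sc Weighted Independent Set} we are given a graph $G$ and a weight function $w:V(G)\to\mathbb{N}$, and we seek an independent set of largest total weight. A graph is {\em $H$-free} if none of its induced subgraphs is isomorphic to $H$. Alekseev~\cite{Ale82} showed that the problem is {\sf NP}-hard on $H$-free graphs unless each component of $H$ is a path or a subdivided claw. This paper concerns the case where $H$ is $P_k$, the path on $k$ vertices.

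Polynomial time algorithms are known for $k=4$~\cite{CLB81}, $k=5$~\cite{LVV14} and $k=6$~\cite{GKPP22}. Gartland and Lokshtanov~\cite{GL20} found the first quasi-polynomial time algorithm for all $k$, with running time $n^{O(k^2\log^3 n)}$. Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{PPR21} lowered this to $n^{O(\log^2 n)}$ for fixed $k$, which to our knowledge is the best bound so far. Quasi-polynomial time was later extended to all the cases that Alekseev left open~\cite{GLMPPR24}. Very recently {\sc List 3-Coloring}, to which the method of~\cite{PPR21} also applies, was solved in polynomial time on $P_k$-free graphs for every $k$~\cite{L3C}. Our first result is the following.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an integer $k$, an $n$-vertex $P_k$-free graph $G$ and a function $w:V(G)\to\mathbb{N}$, finds a maximum weight independent set of $G$ in time $n^{O(k^{21}\log n)}$.
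\end{theorem}

We have not tried to optimize the dependence on $k$, which is worse than in~\cite{GL20}.

For $k\ge7$, polynomial time algorithms have been obtained by forbidding a second graph. They are known for $P_7$-free graphs that are bull-free~\cite{MP18} or have bounded clique number~\cite{CCKPR25}. They are also known, for every $k$, when a complete bipartite graph is excluded as an induced subgraph~\cite{HS26}; see~\cite{CR26} for a generalization. A graph is {\em split} if its vertex set can be partitioned into a clique and an independent set. Our second result says that forbidding any split graph is enough.

\begin{theorem}\label{thm:split}
For every integer $k$ and every split graph $H$, {\sc Weighted Independent Set} is solvable in polynomial time on graphs that are both $P_k$-free and $H$-free.
\end{theorem}

Complete graphs and the bull are split, so Theorem~\ref{thm:split} extends the independent set results of~\cite{MP18,CCKPR25} from $k=7$ to all $k$. As far as we know it is new already for triangle-free $P_8$-free graphs.

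\paragraph{Methods.}
Let $I$ be the optimal solution. The algorithms of~\cite{GL20,PPR21} branch until they have deleted a balanced separator that avoids $I$, and then recurse on the components. A subproblem at recursion depth $\log n$ is therefore described by $\log n$ separators. We show that a constant number of separators suffices. We use a dynamic program that stores one independent set for each member of a family $\F$ of candidate separators, in the spirit of the container and carver methods of~\cite{ACPRS21,CMPPR24}.

The separators are built from {\em tests}. A test is a weighting of the vertices, of bounded total weight, under which every vertex of $I$ has a light neighborhood. The vertices with heavy neighborhoods then avoid $I$. By sampling, they can be covered by a set that still avoids $I$ and is described by $O(\log n)$ vertices. Covering heavy vertices by a logarithmic sample of $I$ goes back to Chudnovsky et al.~\cite{CPPT20}. Bousquet, Lagoutte and Thomass\'e~\cite{BLT14} combined the minimax theorem with sampling to separate cliques from independent sets in graphs that exclude a split graph, and our use of these two tools follows theirs.

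The main work is to prove that the dynamic program succeeds. Call a connected set {\em bad} if the program fails on it. We first show that a bad set whose boundary is covered by few tests contains two bad sets with no edges between them, whose boundaries need only $k$ more tests. This step adapts arguments about havens and fractional covers from the theory of tree decompositions~\cite{ST93,GM14}. We then use this repeatedly, together with a double counting argument, to build longer and longer induced paths inside any bad set. As in Gy\'arf\'as' path argument~\cite{Gya87}, the process cannot last $k$ steps, so there is no bad set. Maximum packings of pairwise non-adjacent sets are also central in~\cite{HS26}, and sets whose neighbors start long induced paths appear in recent work on coloring~\cite{P9}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $n=|V(G)|$. We assume $n\ge2$ and $k\ge3$. We write $N(v)$ for the set of neighbors of $v$, and $N(A)$ for the set of vertices outside $A$ with a neighbor in $A$. A nonempty set $A$ is {\em connected} if $G[A]$ is. The {\em components} of a set $A$ are the vertex sets of the components of $G[A]$. Two sets {\em touch} if they intersect or are joined by an edge, and otherwise they are {\em anticomplete}.

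A {\em weighting} is a function $\nu:V(G)\to\mathbb{R}_{\ge0}$. We write $\nu(A)=\sum_{v\in A}\nu(v)$ and call $\nu(V(G))$ the {\em mass} of $\nu$. A weighting is {\em on} $A$ if its support lies in $A$, and a {\em distribution} is a weighting of mass $1$. The weighting $\mathbf{1}_v$ is $1$ at $v$ and $0$ elsewhere, and $\nu|_A$ agrees with $\nu$ on $A$ and is $0$ elsewhere.

We number the vertices $v_1,\dots,v_n$ and replace $w(v_i)$ by $2^{n+1}w(v_i)+2^i$. Now all weights are positive, distinct sets have distinct weights, and the unique maximum weight independent set is also optimal for the original weights. We denote this set by $I$ throughout. A set is {\em $I$-free} if it is disjoint from $I$. As in~\cite{GL20}, running times count arithmetic operations on weights as single steps.

A {\em link} is a connected set with at least $2$ and at most $k$ vertices. A {\em chain} is a sequence of links $Q_1,\dots,Q_\ell$ such that $Q_i$ intersects $Q_{i+1}$ for all $i<\ell$, and $Q_i$ is anticomplete to $Q_j$ whenever $|i-j|\ge2$. The analysis of our algorithm uses $P_k$-freeness only through the following observation.

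\begin{observation}\label{obs:links}
Let $G$ be $P_k$-free.
\begin{enumerate}
\item[(a)] If $R$ is connected and $|R|\ge2$, then any two vertices of $R$, possibly equal, lie in a link contained in $R$.
\item[(b)] There is no chain of $k$ links.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), take a shortest path in $G[R]$ between the two vertices, or an edge if they are equal. For (b), suppose that $Q_1,\dots,Q_k$ is a chain. Let $P$ be a shortest path in $G[Q_1\cup\dots\cup Q_k]$ from a vertex of $Q_1$ to a vertex of $Q_k$. Label each vertex of $P$ with the index of a link containing it, giving the two ends the labels $1$ and $k$. Labels of adjacent vertices differ by at most one. So the induced path $P$ has at least $k$ vertices, a contradiction.
\end{proof}

\section{An $n^{O(\log n)}$ Time Algorithm for $P_k$-Free Graphs}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. From now on $G$ is $P_k$-free. The algorithm ALG receives a nonempty family $\F$ of vertex sets, and keeps for each $X\in\F$ an independent set $T[X]$ of $G-X$. It repeatedly tries to improve $T[X]$ on one component at a time.

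\medskip
\noindent\textbf{ALG}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $G$, $w$, $\F$.
\STATE $T[X]\gets\emptyset$ for all $X\in\F$
\FOR{$n|\F|+1$ rounds}
\FOR{each $X\in\F$ and each component $K$ of $G-X$}
\FOR{each $J$ that is a single vertex or an entry $T[X']$ with $X'\in\F$}
\IF{$w(J\cap K)>w(T[X]\cap K)$}
\STATE $T[X]\gets (T[X]\setminus K)\cup(J\cap K)$
\ENDIF
\ENDFOR
\ENDFOR
\ENDFOR
\RETURN the entry $T[X]$ of largest weight
\end{algorithmic}
\medskip

Every entry stays independent, and the running time is polynomial in $n$ and $|\F|$. We now describe a property of $\F$ that makes ALG correct. Set
\[
\eta=k^{-3},\qquad m=4k^4,\qquad M=20k^7,\qquad \eps=\frac1{M(M+1)},\qquad B=k^7 .
\]

\begin{definition}\label{def:test}
For a weighting $\nu$, let $\Gamma(\nu)=\{v\in V(G):\nu(N(v))\ge1\}$. A {\em test} is a weighting $\nu$ of mass at most $M$ such that $\nu(N(x))\le1/2$ for all $x\in I$.
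\end{definition}

If $\nu$ is a test then $\Gamma(\nu)$ is $I$-free. Every weighting on $I$ of mass at most $M$ is a test. The next definition lets us keep track of the supports of tests, which matters only in Section~\ref{sec:split}.

\begin{definition}\label{def:sample}
A positive integer $s$ is a {\em sample bound} if the following two statements hold.
\begin{enumerate}
\item[(S1)] For every distribution $p$ on $I$ there is a distribution $\pi$ on $I$, with support of size at most $s$, such that $\pi(N(v))\ge p(N(v))-\eps$ for all $v\in V(G)$.
\item[(S2)] For every random set $Q$ of at most $k$ vertices there is a random set $Q'$ that takes at most $s$ values, all of them values of $Q$, such that $\Pr[Q'=\emptyset]\le\Pr[Q=\emptyset]+\eps$ and $\E|Q'\cap N(z)|\le\E|Q\cap N(z)|+\eps$ for all $z\in I$.
\end{enumerate}
\end{definition}

Fix a sample bound $s$. A test is {\em admissible} if it is on $I$ or its support has at most $ks^3$ vertices. The number $2^n$ is always a sample bound, as we may take $\pi=p$ and $Q'=Q$, and then all tests are admissible. This is the choice we make for Theorem~\ref{thm:main}.

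\begin{definition}\label{def:cheap}
A set is {\em $b$-cheap} if it is contained in the union of at most $b$ sets $\Gamma(\nu)$, where each $\nu$ is an admissible test. A {\em region} is a connected set $C$ such that $N(C)$ is $I$-free, and it is a {\em $b$-region} if $N(C)$ is $b$-cheap. The family $\F$ is {\em sufficient} if every $B$-cheap set is contained in an $I$-free member of $\F$.
\end{definition}

A $b$-region is also a $b'$-region for all $b'\ge b$. If $C$ is a $b$-region and $W$ is $b'$-cheap, then every component of $C\setminus W$ is a $(b+b')$-region. Most of this section is devoted to the following lemma.

\begin{lemma}\label{lem:correct}
If $\F$ is sufficient then {\rm ALG} returns $I$.
\end{lemma}

Fix a sufficient family $\F$. If $K$ is a region and $J\subseteq K$ is independent, then $(I\setminus K)\cup J$ is independent. So $I\cap K$ is the unique heaviest independent subset of $K$. This applies in particular when $X\in\F$ is $I$-free and $K$ is a component of $G-X$. We say that such a pair $(X,K)$ is {\em finished} if $T[X]\cap K=I\cap K$.

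A finished pair stays finished, and there are at most $n|\F|$ pairs. Hence there is a round of ALG in which no pair becomes finished. Fix such a round. From now on ``finished'' refers to the state of the table during this round.

\begin{definition}\label{def:bad}
A set $A$ is {\em solved} if $|A\cap I|\le1$, or if there is an $I$-free $X\in\F$ such that every vertex of $A\cap I$ lies in a component $K$ of $G-X$ with $(X,K)$ finished. Otherwise $A$ is {\em bad}.
\end{definition}

Every superset of a bad set is bad, and every bad set contains at least two vertices of $I$.

\begin{lemma}\label{lem:bad}
The following statements hold.
\begin{enumerate}
\item[(a)] If {\rm ALG} does not return $I$, then there is a bad $0$-region.
\item[(b)] If $C$ is a bad $b$-region, $W$ is $b'$-cheap and $b+b'\le B$, then some component of $C\setminus W$ is bad.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\in\F$ be $I$-free and let $K$ be a solved component of $G-X$. During the fixed round, line 6 is executed for $X$ and $K$ with some $J\supseteq I\cap K$. After this step $(X,K)$ is finished. By the choice of the round it was finished already. So {\em every solved component of $G-X$ gives a finished pair}.

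For (a), take any $I$-free $X\in\F$. If all components of $G$ are solved then so are all components of $G-X$. Then $T[X]=I$ and ALG returns $I$. So some component of $G$ is bad, and it is a $0$-region.

For (b), take an $I$-free $X\in\F$ containing $N(C)\cup W$. Each component of $G-X$ that meets $C$ lies inside a component of $C\setminus W$. Suppose that all components of $C\setminus W$ are solved. Then all components of $G-X$ that meet $C$ give finished pairs. They cover $C\cap I$, so $C$ is solved, a contradiction.
\end{proof}

Our first goal is to show that bad regions can be split at a small cost.

\begin{lemma}\label{lem:split}
If $b+k\le B$, then every bad $b$-region $C$ contains two anticomplete bad $(b+k)$-regions.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:bad}(b), for every $k$-cheap set $X$ there is then exactly one bad component of $C\setminus X$. Call it $\beta(X)$. Every bad connected subset of $C\setminus X$ lies in $\beta(X)$. In particular $\beta(X')\subseteq\beta(X)$ whenever $X\subseteq X'$ are both $k$-cheap. We will construct a chain of $k$ links. First we find a distribution that stays concentrated in the bad component when any light weighting on $I$ is used to cut.

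\begin{claim}\label{cl:linked}
For every $(k-1)$-cheap set $X$ there is a distribution $\pi_X$ on $I$, with support of size at most $s$, such that every weighting $\mu$ on $I$ of mass at most $m$ satisfies
\[
\pi_X\bigl(\beta(X\cup\Gamma(\mu))\bigr)\ge1-\eta/4 .
\]
\end{claim}

Choose a distribution $p$ on $I$ for which $D=\beta(X\cup\Gamma(Mp))$ is as small as possible. Let $\pi_X$ be obtained from $p$ by (S1), and put $\lambda=(M+1)\pi_X$. Since $1/M-\eps=1/(M+1)$, we have $\Gamma(Mp)\subseteq\Gamma(\lambda)$.

Let $\mu$ be as in the claim and put $R=\beta(X\cup\Gamma(\mu))$. Suppose that $\lambda(R)\le M-m-1$, and pick $x\in D\cap I$. The weighting $\lambda|_R+\mu+\mathbf{1}_x$ is on $I$ and has mass at most $M$. So there is a distribution $p'$ on $I$ with
\[
Mp'\ge\lambda|_R+\mu+\mathbf{1}_x
\]
at every vertex. Put $D'=\beta(X\cup\Gamma(Mp'))$. As $\Gamma(\mu)\subseteq\Gamma(Mp')$, we have $D'\subseteq R$.

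Since $R$ is a region, a vertex of $R$ has all its neighbors from $I$ inside $R$. Therefore
\[
\Gamma(Mp)\cap R\subseteq\Gamma(\lambda)\cap R\subseteq\Gamma(\lambda|_R)\subseteq\Gamma(Mp').
\]
Thus the bad connected set $D'$ avoids $X\cup\Gamma(Mp)$, and so $D'\subseteq D$. Moreover $N(x)\subseteq\Gamma(Mp')$, and $D'$ is connected with at least two vertices, so $x\notin D'$. This contradicts the choice of $p$. Hence $\lambda(R)>M-m-1$, which gives $\pi_X(R)>1-\frac{m+2}{M+1}\ge1-\eta/4$. This proves Claim~\ref{cl:linked}.

\medskip
We fix one such distribution $\pi_X$ for each $X$. Next we join two of these distributions by links that give little weight to the neighborhood of any vertex of $I$.

\begin{claim}\label{cl:route}
Let $X\subseteq X'$ be $(k-1)$-cheap. For each pair $x,x'\in I$ there is a random set $Q(x,x')$ that takes at most $s$ values, each of them either empty or a link in $C\setminus X$ containing $x$ and $x'$, with the following property. If $x\sim\pi_X$ and $x'\sim\pi_{X'}$ are independent and $Q$ is then drawn as $Q(x,x')$, we have
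\[
\Pr[Q=\emptyset]\le\eta\qquad\text{and}\qquad\E|Q\cap N(z)|\le\eta\quad\text{for all }z\in I .
\]
\end{claim}

Consider the following finite zero-sum game. The first player picks a function $\phi$ that assigns to each pair $x,x'\in I$ either $\emptyset$ or a link in $C\setminus X$ containing $x$ and $x'$. The second player picks $z\in I\cup\{*\}$. The first player pays $\E|\phi(x,x')\cap N(z)|$ if $z\in I$, and pays $\Pr[\phi(x,x')=\emptyset]$ if $z=*$. Here $x\sim\pi_X$ and $x'\sim\pi_{X'}$ are independent.

Let $q$ be a mixed strategy of the second player. Define a weighting $\mu$ on $I$ by $\mu(z)=m\,q(z)$, and put $R=\beta(X\cup\Gamma(\mu))$. Since $R\supseteq\beta(X'\cup\Gamma(\mu))$, Claim~\ref{cl:linked} shows that both $\pi_X(R)$ and $\pi_{X'}(R)$ are at least $1-\eta/4$. Using Observation~\ref{obs:links}(a), let $\phi(x,x')$ be a link in $R$ containing $x$ and $x'$ when both lie in $R$, and let it be empty otherwise. Every $v\in R$ lies outside $\Gamma(\mu)$, so $q(N(v)\cap I)<1/m$. The expected payment of $\phi$ against $q$ is therefore at most $k/m+\eta/2=3\eta/4$.

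By the minimax theorem there is a random $\phi$ whose expected payment is at most $3\eta/4$ against every $z\in I\cup\{*\}$. For each pair $x,x'$, apply (S2) to the random set $\phi(x,x')$ to obtain $Q(x,x')$. Each expected payment grows by at most $\eps\le\eta/4$. This proves Claim~\ref{cl:route}.

\medskip
We now define sets $X_1\subseteq X_2\subseteq\cdots$, starting from $X_1=X_2=\emptyset$. For $j=1,\dots,k$ in turn, apply Claim~\ref{cl:route} to $X_j\subseteq X_{j+1}$. Let $Q_j(x,x')$ and $Q_j$ be the resulting random sets, and put
\[
\nu_j(u)=\frac{\Pr[u\in Q_j]}{2\eta},\qquad X_{j+2}=X_{j+1}\cup\Gamma(\nu_j).
\]
The weighting $\nu_j$ has mass at most $k/(2\eta)\le M$, and $\nu_j(N(z))\le1/2$ for all $z\in I$ by Claim~\ref{cl:route}. Its support has at most $s^2\cdot s\cdot k$ vertices. So $\nu_j$ is an admissible test. It follows that $X_1,\dots,X_{k+1}$ are all $(k-1)$-cheap, and every application of the claim is legitimate.

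Draw $x_1,\dots,x_{k+1}$ independently with $x_j\sim\pi_{X_j}$. Given these vertices, draw $Q_1,\dots,Q_k$ independently, with $Q_j$ distributed as $Q_j(x_j,x_{j+1})$. Let $j'\ge j+2$. Then $Q_j$ and $Q_{j'}$ are independent random sets. Also $Q_{j'}$ avoids $X_{j'}\supseteq\Gamma(\nu_j)$, and each vertex outside $\Gamma(\nu_j)$ has fewer than $2\eta$ neighbors in $Q_j$ in expectation. So the probability that some vertex of $Q_{j'}$ has a neighbor in $Q_j$ is at most $2k\eta$. If two links touch, even just by intersecting, then a vertex of one has a neighbor in the other.

The probability that some $Q_j$ is empty, or that two non-consecutive sets touch, is thus at most
\[
k\eta+\binom k2\cdot2k\eta=(k+k^3-k^2)\,\eta<1 .
\]
If neither happens then $x_{j+1}\in Q_j\cap Q_{j+1}$ for all $j<k$, so $Q_1,\dots,Q_k$ is a chain. This contradicts Observation~\ref{obs:links}(b).
\end{proof}

Applying Lemma~\ref{lem:split} $k+1$ times, each time to one of the two regions just obtained, gives the following.

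\begin{corollary}\label{cor:many}
If $b+k(k+1)\le B$, then every bad $b$-region contains $k+2$ pairwise anticomplete bad $(b+k(k+1))$-regions.
\end{corollary}

We next use Corollary~\ref{cor:many} to build long chains. To be able to extend a chain we keep several of them at once. The {\em tail} of a chain $Q_1,\dots,Q_\ell$ is the set $Q_2\cup\dots\cup Q_\ell$, which is empty when $\ell=1$.

\begin{definition}\label{def:fan}
An {\em $\ell$-fan} in a set $D$ consists of a bad connected set $A\subseteq D$, called the {\em base}, a vertex $r\in A$, called the {\em root}, and a list of $k+1$ chains of $\ell$ links each, all inside $D$, such that:
\begin{enumerate}
\item[(i)] the first link of each chain contains $r$;
\item[(ii)] the $k+1$ tails are pairwise anticomplete, and they are anticomplete to $A$;
\item[(iii)] no vertex of $I$ has neighbors in two of the tails.
\end{enumerate}
The {\em shadow} of the fan is the set of vertices that have neighbors in at least two of the tails.
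\end{definition}

\begin{observation}\label{obs:shadow}
Let $S$ be the shadow of an $\ell$-fan with $\ell\le k$. Then $S$ is $\binom{k^3}{2}$-cheap and disjoint from the base. Every link disjoint from $S$ is anticomplete to at least one of the tails.
\end{observation}

\begin{proof}
The tails have at most $(k+1)k(k-1)<k^3$ vertices in total. The set $S$ is the union of the sets $N(u)\cap N(u')=\Gamma\bigl(\frac12\mathbf{1}_u+\frac12\mathbf{1}_{u'}\bigr)$ over all pairs $u,u'$ from different tails. By (iii) each of these weightings is a test, and it is admissible because its support has two vertices. By (ii), $S$ is disjoint from the base.

A vertex outside $S$ touches at most one tail: this follows from (ii) if it lies in a tail, and from the definition of $S$ otherwise. A link has at most $k$ vertices and there are $k+1$ tails, so the last statement follows.
\end{proof}

\begin{lemma}\label{lem:fan}
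For $1\le\ell\le k$, every bad $(B-(\ell-1)k^6)$-region contains an $\ell$-fan.
\end{lemma}

\begin{proof}
We use induction on $\ell$. For $\ell=1$, take the region itself as the base and any of its vertices as the root. Let all $k+1$ chains consist of the same link containing the root.

Now let $1\le\ell<k$, put $b=B-\ell k^6$, and let $C$ be a bad $b$-region. The induction hypothesis says that every bad $(b+k^6)$-region contains an $\ell$-fan. We must find an $(\ell+1)$-fan in $C$.

Choose pairwise anticomplete regions $D_1,\dots,D_t\subseteq C$, each containing an $\ell$-fan, with $t$ as large as possible. We do not require $N(D_i)$ to be cheap. Since $C$ itself contains an $\ell$-fan, $t\ge1$. Fix an $\ell$-fan in each $D_i$, with base $A_i$, root $r_i$ and shadow $S_i$. By Observation~\ref{obs:shadow}, $A_i$ lies in a component $R_i$ of $C\setminus S_i$. This component is a bad $\bigl(b+\binom{k^3}{2}\bigr)$-region.

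We have $\binom{k^3}{2}+k(k+1)\le k^6$. So by Corollary~\ref{cor:many}, $R_i$ contains $k+2$ pairwise anticomplete bad $(b+k^6)$-regions, and each of them contains an $\ell$-fan. If $R_i$ touched at most $k+1$ of the sets $D_1,\dots,D_t$, we could replace those sets by these $k+2$ regions and increase $t$. Hence $R_i$ touches $D_j$ for at least $k+1$ indices $j\ne i$.

For such an index $j$, the set $D_j$ is disjoint from $S_i$, since every vertex of $S_i$ has a neighbor in $D_i$. As $D_j$ is a connected subset of $C\setminus S_i$ that touches $R_i$, we get $D_j\subseteq R_i$. So there are at least $(k+1)t$ pairs $(i,j)$ with $i\ne j$ and $D_j\subseteq R_i$. By averaging, there are an index $j$ and a set $L$ of $k+1$ indices other than $j$ such that $D_j\subseteq R_i$ for all $i\in L$.

We take $D_j$ as the new base. It is bad because it contains $A_j$. Let the new root be any vertex $r\in D_j$. For each $i\in L$, Observation~\ref{obs:links}(a) gives a link $Q\subseteq R_i$ containing $r$ and $r_i$. This link avoids $S_i$. By Observation~\ref{obs:shadow}, the fan in $D_i$ has a chain $Q_1,\dots,Q_\ell$ whose tail is anticomplete to $Q$. Since $r_i\in Q\cap Q_1$, the sequence $Q,Q_1,\dots,Q_\ell$ is a chain of $\ell+1$ links in $C$. Its first link contains $r$, and its tail lies in $D_i$.

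These $k+1$ chains satisfy (i). They satisfy (ii) because $D_1,\dots,D_t$ are pairwise anticomplete. Finally, each $D_i$ is a region, so a vertex of $I$ with a neighbor in $D_i$ belongs to $D_i$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:correct}]
Suppose that ALG does not return $I$. By Lemma~\ref{lem:bad}(a) there is a bad $0$-region. Since $B-(k-1)k^6\ge0$, Lemma~\ref{lem:fan} gives a $k$-fan, and hence a chain of $k$ links. This contradicts Observation~\ref{obs:links}(b).
\end{proof}

It remains to construct a sufficient family without knowing $I$. Let $h=\lceil13M^2\ln(4n)\rceil$. A {\em threshold set} is a set of the form
\[
\bigl\{v\in V(G):\ |\{i: u_i\in N(v)\}|\ge\tau\bigr\},
\]
where $u_1,\dots,u_h$ is a sequence of vertices and $\tau\in\{1,\dots,h+1\}$. Taking $\tau=h+1$ gives the empty set.

\begin{lemma}\label{lem:threshold}
For every test $\nu$, the set $\Gamma(\nu)$ is contained in an $I$-free threshold set.
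\end{lemma}

\begin{proof}
Let $c\le M$ be the mass of $\nu$. We may assume $c>0$. Draw $u_1,\dots,u_h$ independently from $p=\nu/c$, and let $f(v)=|\{i:u_i\in N(v)\}|$. By Hoeffding's inequality, for each vertex $v$,
\[
\Pr\Bigl[\,\bigl|f(v)/h-p(N(v))\bigr|>\tfrac1{5M}\Bigr]\le2e^{-2h/(25M^2)}\le\frac1{2n}.
\]
So we can fix a sequence for which this event fails for every $v$. For $v\in\Gamma(\nu)$ and $x\in I$ we have $p(N(v))-p(N(x))\ge\frac1{2c}>\frac2{5M}$, and therefore $f(v)>f(x)$. Take $\tau=1+\max_{x\in I}f(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\F$ consist of all unions of at most $B$ threshold sets. It has at most $((h+1)n^h)^B=n^{O(k^{21}\log n)}$ members, and it can be listed within the same time bound. By Lemma~\ref{lem:threshold} it is sufficient for the sample bound $s=2^n$. By Lemma~\ref{lem:correct}, ALG returns $I$, and it does so in time polynomial in $n$ and $|\F|$.
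\end{proof}

\section{Forbidding a Split Graph}\label{sec:split}

In this section we prove Theorem~\ref{thm:split}. The algorithm is again ALG, and only the family $\F$ changes. The point is that excluding a split graph gives a sample bound that does not depend on $n$.

A set system {\em shatters} a set $D$ if every subset of $D$ is the intersection of $D$ with a member of the system. Its {\em VC-dimension} is the largest size of a shattered set. We use three classical results.
\begin{itemize}
\item (Erd\H{o}s and Hajnal~\cite{EH89}.) For each $k$ there is $c>0$ such that every $P_k$-free graph on $t$ vertices has a clique or an independent set of size at least $2^{c\sqrt{\log_2 t}}$.
\item (Sauer~\cite{Sau72}, Shelah~\cite{She72}.) A system of more than $\sum_{i<a}\binom di$ distinct subsets of a $d$-element set shatters a set of size $a$.
\item (Vapnik and Chervonenkis~\cite{VC71}.) For all $d$ and $\gamma,\delta>0$, the following holds for all large enough $s$. Take any system of VC-dimension at most $d$ on a finite set, and $s$ independent samples from any probability distribution on that set. With probability at least $1-\delta$, every member of the system has a sample frequency within $\gamma$ of its probability.
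\end{itemize}

\begin{lemma}\label{lem:vc}
For every $k$ and every split graph $H$ there is an integer $d$ such that, if $G$ is $P_k$-free and $H$-free, the system $\{N(v):v\in V(G)\}$ shatters no independent set of size $d$.
\end{lemma}

\begin{proof}
Put $a=\max(k,|V(H)|)$, and suppose that an independent set $D$ of size $d$ is shattered. For each nonempty subset of $D$, choose a vertex whose neighborhood meets $D$ in exactly that subset. These $2^d-1$ vertices lie outside $D$. They contain a clique or an independent set $A$ of size at least $2^{c\sqrt{d-1}}$, which exceeds $\sum_{i<a}\binom di$ when $d$ is large enough. So the neighborhoods of the vertices of $A$ shatter a set $D'\subseteq D$ of size $a$.

Let $H'=H$ if $A$ is a clique, and let $H'=P_k$ otherwise. Partition $V(H')$ into an independent set $V_1$ and a set $V_2$ that is a clique in the first case and independent in the second. Identify $V(H')$ with a subset of $D'$. For each $u\in V_2$ choose $y_u\in A$ with
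\[
N(y_u)\cap D'=(N_{H'}(u)\cap V_1)\cup\{u\}.
\]
The vertices $y_u$ are distinct, and together with $V_1$ they induce a copy of $H'$ in $G$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:samplebound}
For every $k$ and every split graph $H$ there is an integer $s$ that is a sample bound whenever $G$ is $P_k$-free and $H$-free.
\end{lemma}

\begin{proof}
Let $d$ be as in Lemma~\ref{lem:vc}. The system $\{N(v)\cap I:v\in V(G)\}$ has VC-dimension less than $d$. So for large $s$, depending only on $k$ and $d$, the empirical distribution of $s$ samples from $p$ satisfies (S1) with positive probability.

The system $\{N(z):z\in I\}$ has VC-dimension less than $2^d$. Indeed, suppose that it shatters $2^d$ vertices, and index them by the subsets of $\{1,\dots,d\}$. For each $i$ there is $z_i\in I$ adjacent to exactly those of them whose index contains $i$. Then $\{z_1,\dots,z_d\}$ is a shattered independent set of size $d$, contradicting Lemma~\ref{lem:vc}. Add a new point $\bot$ to the ground set and add the set $\{\bot\}$ to the system. The VC-dimension is now at most $2^d$.

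Given $Q$ as in (S2), write each value of $Q$ as a $k$-tuple, listing its vertices first and padding with $\bot$. Draw $s$ independent copies of this tuple, and apply the theorem of Vapnik and Chervonenkis to each coordinate with $\gamma=\eps/k$ and $\delta=1/(2k)$. For large $s$, again depending only on $k$ and $d$, there is an outcome in which all $k$ coordinates are approximated within $\eps/k$. Let $Q'$ be a uniformly random one of the $s$ copies in this outcome. The number $|Q\cap N(z)|$ counts the coordinates that lie in $N(z)$, and $Q=\emptyset$ exactly when the first coordinate is $\bot$. Hence $Q'$ satisfies (S2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $s$ be the constant from Lemma~\ref{lem:samplebound}. Call a set {\em basic} if it has the form $\{v\in V(G):N(v)\cap Z\in\mathcal{Z}\}$, where $Z$ is a set of at most $ks^3$ vertices and $\mathcal{Z}$ is a family of subsets of $Z$. Let $\F$ consist of all unions of at most $B$ basic sets. For fixed $k$ and $H$ this family can be listed in polynomial time. By Lemma~\ref{lem:correct} it remains to show that, for every admissible test $\nu$, the set $\Gamma(\nu)$ lies in an $I$-free basic set.

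If the support of $\nu$ has at most $ks^3$ vertices, then $\Gamma(\nu)$ is itself basic and $I$-free. Otherwise $\nu$ is a nonzero weighting on $I$. Apply (S1) to $p=\nu/\nu(I)$, and let $Z\subseteq I$ be the support of the resulting distribution $\pi$. Every $v\in\Gamma(\nu)$ satisfies $\pi(N(v))\ge1/M-\eps>0$. So $\Gamma(\nu)$ is contained in the set of vertices with a neighbor in $Z$, which is basic and $I$-free.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that for every fixed $k$, {\sc Weighted Independent Set} on $P_k$-free graphs can be solved in time $n^{O(\log n)}$. We have also shown that it can be solved in polynomial time on every hereditary class of $P_k$-free graphs that does not contain all split graphs.

We were not able to prove the statement one would most like to have, namely that polynomial time suffices for all $P_k$-free graphs. The number of tests in our argument depends only on $k$. The remaining logarithm comes entirely from the sample size in Lemma~\ref{lem:threshold}, and that lemma makes no use of $P_k$-freeness. Its task resembles that of separating cliques from independent sets, which in general graphs requires families of superpolynomial size~\cite{Goo15}. We therefore expect that a polynomial time algorithm would have to exploit the absence of long induced paths in this step as well.

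\end{document}
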